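\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\C}{\mathcal{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Nonsingular $\C^1$ transformations and wandering domains]{On nonsingular $\C^1$ transformations and wandering domains over non-archimedean local fields}
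\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a structure theorem for all nonsingular $\C^1$ transformations of a compact-open subset of a non-archimedean local field, extending the theorem of Kingsbery, Levin, Preygel and Silva for those that preserve Haar measure. When the critical points are tame, the decomposition has finitely many pieces, and weak mixing implies mixing for every absolutely continuous invariant probability measure. We then show that finiteness fails for polynomials with wild critical points. In particular, over every non-archimedean local field there is a polynomial with a wandering Fatou component. This disproves the no wandering domains conjecture for $p$-adic fields, already over $\QQ_p$ and for every prime $p$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

A $p$-adic polynomial that maps a ball into itself can be studied as a measurable dynamical system, with Haar measure as the reference measure. An early example is $(x^p-x)/p$ on $\ZZ_p$, which Woodcock and Smart \cite{WS} identified with a Bernoulli shift. Kingsbery, Levin, Preygel and Silva \cite[Theorem 5.6]{KLPS} proved that every Haar measure-preserving $\C^1$ transformation $T$ of a compact-open subset of a non-archimedean local field $K$ is a finite disjoint union of local isometries and ergodic Markov transformations. They deduced that such a $T$ is mixing as soon as it is weakly mixing.

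Invariance of Haar measure forces $|T'|\ge1$, so it excludes both contraction and critical points. Topological descriptions are known for several other classes of maps; see Fan, Liao, Wang and Zhou \cite{FLWZ} for repellers and Fan and Liao \cite{FL} for polynomials over $\ZZ_p$. Closest to our work, Fan, Liao, Nie and Wang \cite{FLNW} decompose the dynamics of a $p$-adic rational map, using a countable Markov shift, provided that every critical point in the Julia set is eventually periodic.

Any description of all polynomial maps has to decide whether wandering domains exist. Benedetto \cite{Be00} proved that a rational map over a finite extension of $\QQ_p$ has none, unless its Julia set contains a recurrent critical point that is \emph{wild}, meaning that $p$ divides the local degree. In characteristic $p$ the same holds if the Julia set has no wild critical point at all \cite[Theorem 17.4]{Trends}. It was conjectured that the hypothesis on critical points is unnecessary; see \cite{Be00,RL} for $p$-adic fields, and \cite[Question (1)]{Be05} and \cite{Be06} for local fields in general. Benedetto \cite{Be02,Be06} constructed wandering domains over complete algebraically closed fields, which are not locally compact, and Rivera-Letelier \cite{RL} constructed wild recurrent critical points over $\QQ_p$.

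We first replace invariance of Haar measure by nonsingularity, which holds for every polynomial with non-zero derivative. Theorem~\ref{thm:structure} shows that almost every orbit falls into a cycle of balls permuted isometrically, converges to an attracting cycle, falls into a Markov component, starts in a wandering ball, or is transient. The last two kinds of orbit accumulate on critical points. For polynomials without wild critical points, and more generally for \emph{tame} maps, we make no assumption on the critical orbits and prove that the decomposition is finite (Theorem~\ref{thm:finite}). For these maps we also show that every absolutely continuous invariant probability measure splits into isometric and Markov parts (Theorem~\ref{thm:acip}), so that weak mixing again implies mixing.

One would like the finite decomposition to hold for all polynomials, and we show that it does not. By Theorems~\ref{thm:zero} and~\ref{thm:p}, \emph{for every non-archimedean local field $K$ there is a polynomial over $K$ that maps the ring of integers into itself and has a wandering ball, contained in a wandering Fatou component}. This disproves the conjecture above in both characteristics. All five kinds of orbit thus occur for polynomials, since Example~\ref{ex:transient} provides the transient kind.

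Several of our tools come from other parts of one-dimensional dynamics. The Markov chain is an ultrametric form of the tower of Hofbauer \cite{Ho}; see also Keller \cite{Ke}. The bound on the number of ergodic components is modelled on Blokh and Lyubich \cite{BL}, and its proof uses an analogue of the nice intervals of Martens \cite{Ma}. For rational maps, the absence of wandering balls and the finiteness of the stable cycles in Theorem~\ref{thm:finite} are essentially due to Benedetto \cite{Be00}. That wild ramification can supply the contraction needed by a wandering disc is the idea of \cite{Be02}, and both \cite{Be02} and \cite{RL} select a parameter by successive approximation. Building dynamical examples by Runge approximation goes back to Eremenko and Lyubich \cite{EL}.

The paper is organized as follows. Sections~\ref{sec:markov} and~\ref{sec:notation} collect background. Section~\ref{sec:structure} proves the general structure theorem, and Section~\ref{sec:tame} treats tame maps. Section~\ref{sec:approx} develops a method for prescribing the orbits of a polynomial. Sections~\ref{sec:zero} and~\ref{sec:p} construct wandering domains in characteristic $0$ and in characteristic $p$, respectively.

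\section{Countable Markov shifts}\label{sec:markov}

Let $A$ be a stochastic matrix on a countable set $H$. A \emph{path} is a sequence $(i_n)_{n\ge0}$ in $H$ with $A(i_n,i_{n+1})>0$ for all $n$. We write $\PP_i$ for the law of the Markov chain started at $i$. The following facts are standard; see \cite{Ch} and \cite[Chapter 4]{Aa}, and \cite{BF} for (iii).

\begin{prop}\label{prop:markov}\mbox{}
\begin{enumerate}
\item For each $i$, $\PP_i$-almost every path either enters a recurrent class or visits each state finitely often. No path leaves a recurrent class, and the shift on the paths in such a class is conservative.
\item If $j$ is not positive recurrent, then $A^n(i,j)\to0$ for all $i$. A positive recurrent class carries a positive probability vector $w$ with $wA=w$. Finite recurrent classes are positive recurrent.
\item A recurrent class of period $\ell$ is a disjoint union of sets $R_0,\dots,R_{\ell-1}$ that every path in it visits in cyclic order. For any initial distribution carried by one $R_k$, the tail $\sigma$-algebra is trivial.
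\end{enumerate}
\end{prop}

\section{Notation and analytic preliminaries}\label{sec:notation}

Throughout, $K$ is a non-archimedean local field with ring of integers $\OO$, uniformizer $\pi$, and residue field of order $q$ and characteristic $p$. We normalize the absolute value and the Haar measure $\mu$ by $|\pi|=1/q$ and $\mu(\OO)=1$. A \emph{ball} is a closed ball with radius in $q^{\ZZ}$, so the radius of a ball $B$ equals $\mu(B)$. The \emph{parent} $B^+$ is the ball of radius $q\mu(B)$ containing $B$, and $B$ is one of its $q$ \emph{children}.

The \emph{density} of a measurable set $E$ in $B$ is $\mu(E\cap B)/\mu(B)$, and the Lebesgue density theorem holds. The union of the balls in which $E$ has density at least $\eta$ has measure at most $\mu(E)/\eta$, because the maximal such balls are disjoint. We call this the \emph{maximal inequality}.

As in \cite{KLPS}, $\C^1$ means strictly differentiable. A map $T$ is a \emph{similarity} on $B$ if there is $\lambda>0$ with $|Tx-Ty|=\lambda|x-y|$ for all $x,y\in B$. A $\C^1$ map is a similarity near each point where its derivative is non-zero. A similarity of ratio $\lambda$ maps balls onto balls, and hence multiplies measure by $\lambda$. (See \cite[Lemmas 4.3 and 5.1]{KLPS}, whose proofs of these facts do not use $\lambda\ge1$.) A periodic orbit of period $m$ through $x$ is an \emph{attracting cycle} if $|(T^m)'(x)|<1$, and is \emph{repelling} if $|(T^m)'(x)|>1$.

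We reserve the word \emph{disc} for the completed algebraic closure $\CC_K$ of $K$. The \emph{disc of a ball} is the closed disc with the same center and radius. A polynomial bounded by $M$ on a disc of radius $\rho$ is $(M/\rho)$-Lipschitz there.

Let $T$ be a polynomial of degree at least $2$. If $x$ lies in a disc with bounded forward orbit, then the \emph{Fatou component} of $x$ is the union of all such discs containing $x$. It is itself a disc, and $T$ maps it onto the component of $Tx$; see \cite{Be19}. The component is \emph{wandering} if its forward images are all distinct.

\begin{lemma}\label{lem:fatou}
Let $c$ be a limit of repelling periodic points of the polynomial $T$, or an iterated preimage of such a periodic point. If $x$ lies in a disc with bounded orbit and the orbit of $x$ accumulates on $c$, then the Fatou component of $x$ is wandering.
\end{lemma}
\begin{proof}
The iterates of $T$ are uniformly Lipschitz on a disc with bounded orbit. So neither such a disc nor any of its images contains a repelling periodic point, and $c$ lies in no such disc. Each component met by the orbit of $x$ is therefore at positive distance from $c$. Hence the orbit meets infinitely many components.
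\end{proof}

\section{Structure of nonsingular $\C^1$ transformations}\label{sec:structure}

Let $X\subseteq K$ be compact-open, let $T:X\to X$ be $\C^1$, and put $\Crit=\{x\in X:T'(x)=0\}$. We assume that $T$ is \emph{nonsingular}: preimages of null sets are null. This is equivalent to $\mu(\Crit)=0$. Indeed, $T$ is locally a similarity off $\Crit$, while $T(\Crit)$ is always null, since for each $\epsilon>0$ we can cover $\Crit$ by disjoint balls on which $T$ is $\epsilon$-Lipschitz. The set $X_0$ of points whose orbit avoids $\Crit$ then has full measure. Fix $r$ such that $X$ is a union of balls of radius $r$.

\begin{defn}
A ball $B\subseteq X$ is \emph{small} if $\mu(B)\le r$, and \emph{regular} if it is small and $T$ is a similarity on it. The maximal regular balls are the \emph{cells}. They partition $X\setminus\Crit$, and $P(x)$ denotes the cell containing $x$.

A ball $B$ is \emph{stable} if $T^nB$ is regular for every $n\ge0$. Otherwise $B$ is \emph{unstable}, and the first non-regular ball among $B,TB,T^2B,\dots$ is its \emph{end}. A point of $X_0$ is \emph{stable} if it lies in a stable ball, and \emph{unstable} otherwise.

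If $B$ is stable and $T^mB=B$, then $T^m$ is an isometry of $B$, and we call $B\cup\dots\cup T^{m-1}B$ an \emph{isometric cycle}. A \emph{wandering ball} is a stable ball whose images are pairwise disjoint and do not converge to an attracting cycle.
\end{defn}

A point $x\in X_0$ is stable if and only if $Tx$ is. By compactness, an orbit that meets infinitely many cells accumulates on $\Crit$. The \emph{basin} of an attracting cycle is the set of points whose orbit converges to it. The \emph{basin} of an open set is the set of points whose orbit enters it.

\begin{lemma}\label{lem:stable}
A stable ball lies in the basin of an isometric cycle, lies in the basin of an attracting cycle, or is wandering. The orbit of each point of a wandering ball accumulates on $\Crit$.
\end{lemma}
\begin{proof}
Suppose that $B'$ is stable and $T^kB'$ meets $B'$ for some $k\ge1$. If $T^kB'\supsetneq B'$, then the small balls $T^{jk}B'$ increase strictly with $j$, which is impossible. So either $T^kB'=B'$, or $T^k$ is a contraction of $B'$. Applying this to the images of a stable ball $B$ proves the first claim.

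Now let $B$ be wandering, so that $\mu(T^nB)\to0$. Suppose that its orbit meets only finitely many cells, and let $\rho$ be their least radius. For infinitely many $m$ we have $\mu(T^nB)\le\mu(T^mB)\le\rho$ for all $n\ge m$. For such an $m$, let $B'\supseteq T^mB$ have radius $\rho$. By induction, $T^jB'$ is a ball containing $T^{m+j}B$ of radius $\rho\,\mu(T^{m+j}B)/\mu(T^mB)\le\rho$, and so is regular. Thus $B'$ is stable and $\mu(T^jB')\to0$. The same $B'$ occurs for two values of $m$, so some iterate of $T$ is a contraction of $B'$. Then $B$ is attracted to an attracting cycle, a contradiction.
\end{proof}

The image of a cell may be a proper part of a cell, so the cells need not form a Markov partition. We therefore use more states.

\begin{defn}
Let $H$ be the countable set of balls $T^jP$, where $P$ is a cell, $j\ge0$, and $P,\dots,T^jP$ are regular. For $D,D'\in H$ put
\[ A(D,D')=\begin{cases}\mu(D')/\mu(TD)&\text{if $D'=TD\cap P$ for some cell $P$,}\\0&\text{otherwise.}\end{cases}\]
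This matrix is stochastic because $\mu(\Crit)=0$. For $x\in X_0$, let $Z_n(x)$ be the largest ball $Z\ni x$ such that $Z,\dots,T^nZ$ are regular, and put $D_n(x)=T^nZ_n(x)$.
\end{defn}

\begin{prop}\label{prop:coding}
For $D\in H$ and $x\in D\cap X_0$, let $\Phi_D(x)=\bigl(T^n(D\cap Z_n(x))\bigr)_{n\ge0}$.
\begin{enumerate}
\item $\Phi_D(x)$ is a path, and $\Phi_D$ carries normalized Haar measure on $D$ to $\PP_D$. The points whose path begins with a given admissible word $E_0\dots E_n$ are the points of $X_0$ in a ball, which $T^n$ maps onto $E_n$ through regular balls.
\item If $x$ is stable, then the terms of $\Phi_D(x)$ are eventually stable.
\item If $x$ is unstable, then $\mu(Z_n(x))\to0$ and $D_n(x)$ is a cell for infinitely many $n$. For large $n$, the $n$th term of $\Phi_D(x)$ is $D_n(x)$, and $D_n(Tx)=D_{n+1}(x)$.
\end{enumerate}
\end{prop}
\begin{proof}
The terms $E_n$ of $\Phi_D(x)$ satisfy $E_0=D$ and $E_{n+1}=TE_n\cap P(T^{n+1}x)$. Suppose that $E_0\dots E_n$ corresponds to a ball $Z$ as in (i). Then $T^{n+1}$ is a similarity from $Z$ onto $TE_n$. So the points with next state $E_{n+1}$ form a ball of measure $\mu(Z)A(E_n,E_{n+1})$, and (i) follows by induction.

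The decreasing balls $Z_n(x)$ either shrink to $x$ or are eventually equal to one stable ball, according as $x$ is unstable or stable. Whenever $Z_n(x)\ne Z_{n-1}(x)$ we have $D_n(x)=P(T^nx)$. The last two claims hold as soon as $Z_n(x)\subseteq D$ and $Z_n(Tx)\subseteq TP(x)$.
\end{proof}

A \emph{Markov component} is the union $Y$ of the balls of a recurrent class of $A$ that contains an unstable ball. We call $Y$ \emph{positive} if the class is positive recurrent. The \emph{transient set} consists of the unstable points $x$ with $\mu(D_n(x))\to0$ that are not attracted to an attracting cycle.

\begin{theorem}\label{thm:structure}
Let $T$ be a nonsingular $\C^1$ transformation of a compact-open set $X\subseteq K$. Up to a null set, $X$ is the disjoint union of the following invariant sets:
\begin{enumerate}
\item the union of the basins of the isometric cycles;
\item the union of the basins of the attracting cycles;
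\item the union of the basins of the Markov components;
\item the union of the wandering balls;
\item the transient set.
\end{enumerate}
Every orbit in \textup{(iv)} or \textup{(v)} accumulates on $\Crit$.

The Markov components are pairwise disjoint open sets. On each component $Y$, the map $T$ is a factor of an irreducible recurrent Markov shift, and is conservative and ergodic. Moreover, $Y$ is a disjoint union of open sets $Y_0,\dots,Y_{\ell-1}$, cyclically permuted up to null sets, on each of which $T^\ell$ is exact. If $Y$ is positive, with stationary vector $w$, then
\[ \nu_Y=\sum_D \frac{w(D)}{\mu(D)}\,\mu|_D \]
is an invariant probability measure equivalent to $\mu|_Y$.
\end{theorem}
\begin{proof}
Let $R$ be the class defining $Y$. The successor of a stable state is stable, so all states of $R$ are unstable. Since no path leaves $R$, Proposition~\ref{prop:coding}(ii) shows that $Y$ contains no stable point. If two balls from such classes meet, then they share a point of $X_0$, and the two paths of that point eventually agree by Proposition~\ref{prop:coding}(iii). Hence distinct components are disjoint, and so are the sets $Y_k=\bigcup_{D\in R_k}D$.

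The initial words of a path in $R$ determine a nested sequence of balls. Their intersection is a single point, since otherwise it would be a stable ball in $Y$. This defines a continuous map $\Psi$ from the paths in $R$ to $Y$, which intertwines the shift and $T$. As $\Psi\circ\Phi_D$ is the identity, $\Psi$ carries $\PP_D$ to normalized Haar measure on $D$. The preimage under $\Psi$ of a tail set of $T$ is a tail event, and the preimage of a wandering set is wandering. All the claims about $Y$ now follow from Proposition~\ref{prop:markov}.

Stable points lie in (i), (ii) or (iv) by Lemma~\ref{lem:stable}. For almost every unstable $x$, the path $(D_n(x))=\Phi_{P(x)}(x)$ either enters a recurrent class or visits each state finitely often. In the first case $x$ is in (iii). In the second case $\mu(D_n(x))\to0$, so $x$ is in (ii) or (v). Its orbit then meets infinitely many cells, by Proposition~\ref{prop:coding}(iii), and so accumulates on $\Crit$. The same proposition gives the invariance of (v), and the invariance of the other sets is clear.

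Finally, (i) and (iv) consist of stable points, and (iii) and (v) of unstable ones. The sets (i), (ii) and (iv) are disjoint by their definitions. Almost every orbit in (iii) is dense in its component and visits some state infinitely often, so it lies in neither (ii) nor (v).
\end{proof}

\begin{remark}\label{rem:r}
Replacing $r$ by $r'<r$ changes $\mu(Z_n(x))$ and $\mu(D_n(x))$ by a factor of at most $r/r'$. So the five sets do not depend on $r$.

If $T$ preserves $\mu$, then $|T'|\ge1$ by \cite[Lemma 4.4]{KLPS}. For small $r$, the set $H$ then consists of the balls of radius $r$, and $A$ is the doubly stochastic matrix of \cite{KLPS}. Every state is recurrent, and $\Psi$ is a homeomorphism because the states are disjoint. This recovers \cite[Theorem 5.6]{KLPS}.
\end{remark}

\section{Tame transformations}\label{sec:tame}

\begin{defn}
A $\C^1$ transformation $T:X\to X$ is \emph{tame} if $\Crit$ is finite and each $c\in\Crit$ has constants $\alpha>0$ and $d\ge2$ such that, for $x$ near $c$,
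\begin{equation}\label{eq:tame}
|Tx-Tc|=\alpha|x-c|^d,\qquad |Tx-Ty|=\alpha|x-c|^{d-1}|x-y|\quad\text{if }|x-y|<|x-c|.
\end{equation}
\end{defn}

Taylor expansion shows that a locally analytic map is tame if its local degree at each critical point in $X$ is finite and prime to $p$. This includes every non-constant polynomial of degree less than $p$.

In this section $T$ is tame. We take $r$ so small that every small ball either is regular or contains exactly one critical point, with \eqref{eq:tame} valid on it. For a small ball $B$, let $F(B)$ be the smallest ball containing $TB$.

\begin{lemma}\label{lem:F}
Let $B$ be a small ball.
\begin{enumerate}
\item $T$ is Lipschitz on $B$ with constant $\mu(F(B))/\mu(B)$. Hence every ball $B'\subseteq B$ satisfies $\mu(F(B'))/\mu(F(B))\le\mu(B')/\mu(B)$.
\item If $B$ is regular and $B^+$ is small, then $F(B^+)=(TB)^+$.
\end{enumerate}
\end{lemma}
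\begin{proof}
Both claims are clear when the balls involved are regular. A small ball of radius $\rho$ about $c\in\Crit$ is sent by $F$ to a ball of radius $\alpha\rho^d$. For two of its points, either the second formula of \eqref{eq:tame} applies, or $|x-c|,|y-c|\le|x-y|$ and the first gives $|Tx-Ty|\le\alpha|x-y|^d$. This proves (i). The image of a regular child of this ball has radius $\alpha\rho^d/q$, which proves (ii).
\end{proof}

Let $G$ be the set of $x\in X_0$ whose orbit accumulates on $\Crit$ and does not converge to an attracting cycle.

\begin{lemma}\label{lem:gate}
There are a set $C\subseteq\Crit$ and, for each radius $\epsilon\le r$, balls $V_c(\epsilon)\ni c$ for $c\in C$, with the following property. For every $x\in G$ and all sufficiently small $\epsilon$, some ball $Z\ni x$ has one of the $V_c(\epsilon)$ as its end, and $\mu(Z)\to0$ as $\epsilon\to0$.
\end{lemma}
\begin{proof}
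For small balls, write $B\prec B'$ if for some $m\ge0$ the balls $B,\dots,F^m(B)$ are small and $F^m(B)\subseteq B'$. This relation is transitive. For $c\in\Crit$, let $V_c(\epsilon)$ be the largest small ball $V\ni c$ such that $V\prec B'$ for some ball $B'$ of radius $\epsilon$ about a critical point. These balls decrease as $\epsilon$ decreases. Let $C$ be the set of $c$ for which they shrink to $c$.

We first show that the orbit of $x\in G$ cannot accumulate on a critical point $c\notin C$. For such a $c$, the ball $B=V_c(\epsilon)$ is independent of $\epsilon$ for small $\epsilon$. So all the $F^m(B)$ are small, and their radii have infimum $0$. If the orbit visits $B$ twice, then $F^k(B)$ meets $B$ for some $k\ge1$. We cannot have $F^k(B)\supseteq B$, since the radii would then be bounded below. So $F^k(B)\subsetneq B$, and $T^k$ is a contraction of $B$ by Lemma~\ref{lem:F}. This contradicts $x\in G$.

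Fix $x\in G$. Let $\mathcal Q$ be the set of cells met by its orbit that have radius $r$ or whose parent contains a point of $\Crit\setminus C$. By the previous paragraph $\mathcal Q$ is finite. Only finitely many balls of $X$ contain some $TQ$ with $Q\in\mathcal Q$, and each has at most one end. Take $\epsilon$ so small that no $V_c(\epsilon)$ with $c\in C$ is one of these ends.

Let $n$ be the first time at which $T^nx$ lies in some $V_c(\epsilon)$ with $c\in C$, and put $W_n=V_c(\epsilon)$. By descending induction we construct balls $W_j\ni T^jx$ with end $W_n$. Given $W_{j+1}$, put $P=P(T^jx)$. If $W_{j+1}\subseteq TP$, let $W_j$ be its preimage in $P$.

Suppose instead that $W_{j+1}\supsetneq TP$. By the choice of $\epsilon$ we have $P\notin\mathcal Q$. So $P^+$ is small, is not regular, and contains a point $c'\in C$. Now $F(P^+)=(TP)^+\subseteq W_{j+1}$, so $P^+\prec W_n$. By transitivity and maximality, $P^+\subseteq V_{c'}(\epsilon)$. Thus $T^jx\in V_{c'}(\epsilon)$, contrary to the choice of $n$.

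So we may take $Z=W_0$. Since the $V_c(\epsilon)$ shrink, a fixed ball can serve as $Z$ for only finitely many $\epsilon$. Hence $\mu(Z)\to0$.
\end{proof}

\begin{theorem}\label{thm:finite}
Let $T$ be tame. Then:
\begin{enumerate}
\item there are no wandering balls;
\item up to a null set, the transient set is a union of at most $\#\Crit$ invariant sets on each of which $T$ is ergodic;
\item there are finitely many Markov components, attracting cycles, and maximal isometric cycles.
\end{enumerate}
If $\Crit=\emptyset$, then the transient set is empty and every Markov component is compact, positive, and defined by a finite class.
\end{theorem}
\begin{proof}
\noindent\textbf{(i):} A wandering ball lies in $G$ by Lemma~\ref{lem:stable}, and the points of $G$ are unstable by Lemma~\ref{lem:gate}.

\medskip\noindent\textbf{(ii):} The transient set lies in $G$. Let $E_1,\dots,E_k$ be disjoint invariant subsets of $G$ of positive measure. Apply Lemma~\ref{lem:gate} at a density point of each. Similarities preserve density, so for small $\epsilon$ each $E_i$ has density greater than $1/2$ in some $V_c(\epsilon)$. Hence $k\le\#C$.

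\medskip\noindent\textbf{(iii):} Up to a null set, a Markov component contains the end of each of its states. An end has radius greater than $r$ or contains a critical point. Since the components are disjoint, there are finitely many.

Only finitely many attracting cycles contain a critical point. For every other attracting cycle, and for every maximal isometric cycle, choose a maximal stable ball $B$ meeting it. Then $T^mB\subseteq B$ for some $m\ge1$, and the orbits of the chosen balls are pairwise disjoint. Only finitely many of these orbits contain a ball of radius $r$. For the others, $F^j(B^+)=(T^jB)^+$ is small for all $j$. As $B^+$ is not stable, one of these balls, say $V$, contains a critical point. Also $F^m(V)\subseteq V$.

Suppose that there are infinitely many cycles. Each $V$ has only $q$ children, so some critical point lies in infinitely many distinct balls $V$. Take two of them, $V'\subsetneq V$, and a common value of $m$. By \eqref{eq:tame} and Lemma~\ref{lem:F},
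\[ \frac{\mu(F^m(V'))}{\mu(V)}\le\frac{\mu(F^m(V'))}{\mu(F^m(V))}\le\Bigl(\frac{\mu(V')}{\mu(V)}\Bigr)^d<\frac{\mu(V')}{\mu(V)}. \]
So $T^m$ is a contraction of $V'$, and $V'$ lies in the basin of a single attracting cycle. But $V'$ meets infinitely many of the chosen orbits, a contradiction.

If $\Crit=\emptyset$, then there are finitely many cells. Each unstable state is an image of an unstable cell taken before its end, so there are finitely many unstable states. This gives the last claim.
\end{proof}

\begin{theorem}\label{thm:acip}
Let $T$ be tame, and let $\nu\ll\mu$ be an invariant probability measure. Then $\nu$ is carried by finitely many isometric cycles and positive Markov components. Its restriction to each such component $Y$ is a multiple of $\nu_Y$.
\end{theorem}
\begin{proof}
By Poincar\'e recurrence, $\nu$ gives no mass to the basin of an attracting cycle. Likewise, its mass in the basin of an isometric cycle or Markov component is carried by that cycle or component. On a positive component the claim follows from the ergodicity of $\nu_Y$.

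It remains to rule out a measure $\nu$ carried by the transient set and the components that are not positive. Let $h=d\nu/d\mu$ and $E=\{h>0\}$, so that $\nu$ and $\mu|_E$ are equivalent. By Proposition~\ref{prop:markov}(ii),
\begin{equation}\label{eq:escape}
\nu\{x:D_n(x)=D\}\to0\qquad\text{for every }D\in H.
\end{equation}
Let $J_n$ be the set where $D_n(x)$ is a cell, that is, where $D_n(x)=P(T^nx)$. For every $\rho>0$, invariance gives
\[ \nu(J_n)\le\nu\{\mu(D_n(x))>\rho\}+\nu\{\mu(P(x))\le\rho\}. \]
Hence $\nu(J_n)\to0$.

\medskip\noindent\textit{Step 1: for $\nu$-almost every $x$ and all $n$,}
\begin{equation}\label{eq:cocycle}
|(T^n)'(x)|=h(x)/h(T^nx).
\end{equation}
Invariance means that $h(y)=\sum_{Tx=y}h(x)/|T'(x)|$ almost everywhere. So $u=\log h\circ T-\log h$ satisfies $u+\log|T'|\ge0$ $\nu$-almost everywhere. In particular $u$ is bounded below. Its ergodic averages telescope and tend to $0$ in measure, so by the ergodic theorem $u$ is integrable with integral $0$. Therefore $\log|T'|$ is integrable, and it suffices to prove that $\chi=\int\log|T'|\,d\nu\le0$.

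Put $\xi(x)=\log\bigl(\diam X/\mu(P(x))\bigr)\ge0$. By \eqref{eq:tame}, $\mu(P(x))$ is at least a constant multiple of $|T'(x)|$, so $\xi\in L^1(\nu)$. Writing $D_j=D_j(x)$, we have
\[ \log|(T^n)'(x)|=\log\frac{\mu(D_n)}{\mu(D_0)}-\sum_{j=1}^n\log A(D_{j-1},D_j)\le\sum_{j=0}^n1_{J_j}(x)\,\xi(T^jx). \]
The functions $\xi\circ T^j$ are uniformly integrable and $\nu(J_j)\to0$. Integrating gives $n\chi\le o(n)$, as required.

\medskip\noindent\textit{Step 2: choice of a point.}
By Lusin's theorem, choose a compact set $M\subseteq E$ of unstable points on which $h$ is continuous and \eqref{eq:cocycle} holds. Put $M_n=M\cap T^{-n}M$. Since $\nu(E\setminus M_n)\le2\nu(E\setminus M)$, we can arrange that $\mu(E\setminus M_n)<\mu(E)/(8q)$ for all $n$. Choose a radius $\rho<r$ such that $h(y)<\sqrt q\,h(y')$ whenever $y,y'\in M$ and $|y-y'|\le q\rho$. Then
\begin{equation}\label{eq:distortion}
|(T^n)'(x')|>q^{-1}|(T^n)'(x)|\quad\text{if }x,x'\in M_n\text{ and }|x-x'|,\ |T^nx-T^nx'|\le q\rho.
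\end{equation}
Let $H_\rho$ consist of the unstable states of radius greater than $\rho$, together with their images taken before their ends. This set is finite. For large $n$ there is a point $x\in M_n\setminus J_n$ such that $\mu(Z_n(x))\le\rho$, $D_n(x)\notin H_\rho$, and both $X\setminus E$ and $E\setminus M_n$ have density less than $1/(2q)$ in $Z_n(x)^+$. Indeed, by the maximal inequality the conditions involving $M_n$ exclude a set of Haar measure less than $\mu(E)/2$. The other conditions exclude a subset of $E$ whose measure tends to $0$, by Proposition~\ref{prop:coding}(iii), \eqref{eq:escape} and the density theorem.

\medskip\noindent\textit{Step 3: the contradiction.}
Let $s$ be least with $Z_s(x)=Z_n(x)$. Then $D_s$ is a cell, so $s<n$. For $s\le j\le n$ we have $D_j=T^{j-s}D_s$, and $\mu(D_j)\le\rho$ because $D_n\notin H_\rho$. The map $T^s$ is a similarity from $Z_n(x)^+$ onto $D_s^+$, and $D_s^+$ contains a critical point $c$.

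By the density condition, $M_n$ meets every child of $Z_n(x)^+$. Choose $x'\in M_n$ in the child whose image under $T^s$ contains $c$. Then $|T'(T^sx')|\le q^{-1}|T'(T^sx)|$ by \eqref{eq:tame}. Lemma~\ref{lem:F} gives $T^jx'\in D_j^+$ and $|T'(T^jx')|\le|T'(T^jx)|$ for $s\le j\le n$. Hence $|(T^n)'(x')|\le q^{-1}|(T^n)'(x)|$, contradicting \eqref{eq:distortion}.
\end{proof}

\begin{corollary}\label{cor:mixing}
If a tame transformation is weakly mixing for an invariant probability measure $\nu\ll\mu$, then it is exact, and hence mixing, for $\nu$.
\end{corollary}
\begin{proof}
By ergodicity, $\nu$ is carried by one isometric cycle or equals some $\nu_Y$. All powers of $T$ are weakly mixing. In the first case $\nu$ is therefore carried by a ball on which some $T^m$ is an isometry. Then $|x-y|$ is a non-constant invariant function for $T^m\times T^m$, which is impossible. In the second case $\ell=1$, and Theorem~\ref{thm:structure} applies.
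\end{proof}

\section{Polynomial approximation and selection of parameters}\label{sec:approx}

In this section and the next, $K$ is a finite extension of $\QQ_p$. Balls are balls of $\QQ_p$ unless we say otherwise, and we rescale the absolute value so that $|p|=1/p$. The \emph{depth} of $a+p^k\ZZ_p$ is $k$. We begin with a form of Runge's theorem.

\begin{lemma}\label{lem:runge}
Let $E_1,\dots,E_s\subseteq\ZZ_p$ be disjoint balls, and let $a_i\in E_i$, $g_i\in\QQ_p[x]$, $d\ge1$ and $\epsilon>0$. There is $g\in\QQ_p[x]$ such that:
\begin{enumerate}
\item $|g-g_i|\le\epsilon$ on the disc of $E_i$, for each $i$;
\item $(x-a_i)^d$ divides $g$ whenever it divides $g_i$;
\item $|g|\le1$ at the points of $\OO$ outside these discs.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Delta_i$ be the disc of $E_i$. Cover the rest of $\OO$ by finitely many closed discs $\Delta_j$, $j>s$, that have centers $a_j\in\OO$ and are disjoint from $\Delta_1,\dots,\Delta_s$. Fix $i\le s$. For $j\ne i$, put $R_j(x)=\prod_b(x-b)/(a_i-b)\in\QQ_p[x]$, where $b$ runs over the conjugates of $a_j$ over $\QQ_p$. All these conjugates are at the same distance from $a_i$. So $\sup_{\Delta_i}|R_j-1|<1$ and $\sup_{\Delta_j}|R_j|<1$, and $|R_j|\le1$ on $\Delta_l$ whenever $|a_l-a_i|\le|a_j-a_i|$.

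Order the indices $j\neq i$ by increasing $|a_j-a_i|$, and choose exponents $m_j\ge1$ in turn, each large compared with the earlier ones. Then $Q_i=\prod_jR_j^{m_j}$ satisfies $\sup_{\Delta_i}|Q_i-1|<1$, and for $j\ne i$ it satisfies $\sup_{\Delta_j}|Q_i|<1$ and $Q_i(a_j)=0$. As $m\to\infty$, the power $Q_i^{p^m}$ tends uniformly to $1$ on $\Delta_i$ and to $0$ on the other discs. Take $g=\sum_{i\le s}Q_i^{p^m}g_i$ with $m$ large.
\end{proof}

We will use two kinds of models $g_i$, and take $\epsilon$ small enough for the following to hold. If $g_i$ is affine and non-constant, then $g$ is a similarity on the disc of $E_i$, and $g(E_i)=g_i(E_i)$. If $g_i=\alpha(x-a_i)^d$, then
\begin{equation}\label{eq:eta}
g=\alpha(x-a_i)^d(1+\eta),\qquad\text{where $\eta\in\QQ_p[x]$ and $|\eta|\le p^{-3}$ on the disc of $E_i$.}
\end{equation}

Given $g\in\QQ_p[x]$, consider the family $f_t=g+t$. Each critical point of the form \eqref{eq:eta} has critical value $t$, so we need to control the orbit of $t$ under $f_t$. Call a ball \emph{good} if $g$ is a similarity on its disc.

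\begin{defn}
A \emph{window} is a sequence of balls $U_0,\dots,U_m$, with $m\ge1$, such that for each $i<m$ the ball $U_i$ is good, $U_{i+1}$ has strictly larger radius than $U_0$, and $f_t(U_i)=U_{i+1}$ for all $t\in U_0$. Its \emph{base} is $U_0$, its \emph{head} is $U_m$, and its \emph{depth} is the depth of $U_0$.
\end{defn}

\begin{lemma}\label{lem:window}
Let $U_0,\dots,U_m$ be a window of depth $k$, with base $W$ and head $U$.
\begin{enumerate}
\item Let $U'\subseteq U$ be a ball whose depth exceeds that of $U$ by $e$. Then $U'$ is the head of a window of depth $k+e$ with base in $W$.
\item Suppose that for some $t_0\in W$ the balls $f_{t_0}^i(U)$ are good for $0\le i<\ell$ and have depth less than $k$ for $1\le i\le\ell$. Then $f_{t_0}^\ell(U)$ is the head of a window with base $W$.
\item Let $\Theta\subset U$ be a ball whose depth exceeds that of $U$ by $e\ge1$. There is a window of depth $k+e$, with base $W'\subset W$, whose head has the same depth as $\Theta$ and lies in a child of $U$ disjoint from $\Theta$, and which has the following property. If $t\in W'$ and $Q$ is a good ball with $g(Q)=p^k(1+p^e\ZZ_p)$, then $f_t^{m+1}(Q)=\Theta$. The balls $f_t^i(Q)$ are good for $0\le i\le m$ and have depth at most $k+e$ for $1\le i\le m+1$.
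\end{enumerate}
\end{lemma}
\begin{proof}
Let $\lambda_i$ be the ratio of the radii of $U_i$ and $W$, so that $\lambda_i>1$ for $i\ge1$. Fix $y\in p^k\ZZ_p$ and put $x_i(t)=f_t^i(t+y)\in U_i$. We claim that $x_i$ is a similarity from $W$ onto $U_i$. This is clear for $i=0$. If it holds for $i$, then in
\[ x_{i+1}(t)-x_{i+1}(t')=\bigl[g(x_i(t))-g(x_i(t'))\bigr]+(t-t') \]
the bracket has absolute value $\lambda_{i+1}|t-t'|$ and dominates. This proves the claim.

For a ball $W'\subseteq W$, put $U_i'=\{f_t^i(t):t\in W'\}$. By the claim with $y=0$, this is a ball whose radius is $\lambda_i$ times that of $W'$. For $t\in W'$, the balls $f_t(U_i')$ and $U_{i+1}'$ have the same radius and share a point. So the $U_i'$ form a window, and choosing $W'$ with $U_m'=U'$ gives (i).

For (ii), note that $f_t-f_{t_0}$ is a constant in $p^k\ZZ_p$, and that translation by this constant preserves every ball of depth less than $k$.

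For (iii), put $W'=\{t\in W:f_t^m(t+p^k)\in\Theta\}$. By the claim, this is a ball of depth $k+e$. Restrict the window to $W'$ as above. For $t\in W'$, the distance from $f_t^m(t)$ to $f_t^m(t+p^k)$ is the radius of $U$, which locates the new head. The ball $f_t(Q)=t+p^k+p^{k+e}\ZZ_p$ lies in $U_0$, so its images lie in the $U_i$ and are scaled by the $\lambda_i$. Its image in $U$ has the depth of $\Theta$ and contains $f_t^m(t+p^k)$, so it equals $\Theta$.
\end{proof}

As a first application, we show that the transient set can have positive measure for a tame polynomial. This is a $p$-adic counterpart of the wild attractors of real Fibonacci maps \cite{BKNS}.

\begin{example}\label{ex:transient}
Let $K=\QQ_p$, and let $d\ge2$ be divisible by $p-1$ and prime to $p$. Put $B_n=1+p^n\ZZ_p$, and call the children of $B_n$ other than $B_{n+1}$ the \emph{$n$-tiles}. Apply Lemma~\ref{lem:runge} with the model $(x-1)^d$ on $B_2$, with affine maps of $p^{2d}\ZZ_p$ and of each $1$-tile onto $B_1$, and with affine maps onto $\ZZ_p$ on finitely many balls partitioning the rest of $\ZZ_p$. For $n\ge2$, each $n$-tile is good and has image $p^{dn}(1+p\ZZ_p)$ under $g$.

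Suppose we have a window of depth $dn$ with head $B_{n-1}$. Suppose also that, for $t$ in its base, $f_t$ carries each $(n-1)$-tile onto $B_{n-1}$ through good balls of depth at most $d(n-1)+1$. This holds for $n=2$. Apply Lemma~\ref{lem:window}(iii) with $\Theta=B_n$. The head becomes an $(n-1)$-tile, and part (ii) turns it into $B_{n-1}$. Next, $d-2$ times in succession, restrict the head to an $(n-1)$-tile and apply (ii). Finally restrict it to $B_n$. This gives the same situation for $n+1$.

Let $t$ be the point common to all the bases. Then $T=f_t$ is a tame transformation of $\ZZ_p$. With $r=1$, every $n$-tile is a cell with end $B_n$. So every $x\in B_2\cap X_0$ is unstable, and its path passes through $n_i$-tiles with $n_0\le n_1\le\cdots$. Each inequality is strict with conditional probability $1/p$, so $n_i\to\infty$ almost surely. Since a state determines its end, no state then recurs infinitely often. Each $n$-tile contains a repelling periodic point, so the accumulation point $1$ is not on an attracting cycle. Hence almost every point of $B_2$ is transient.
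\end{example}

\section{Polynomial maps with wandering domains over $\QQ_p$}\label{sec:zero}

\begin{theorem}\label{thm:zero}
Let $p$ be any prime, and let $K$ be any finite extension of $\QQ_p$.
\begin{enumerate}
\item There is $T\in\QQ_p[x]$ with $T(\OO)\subseteq\OO$ that has a wandering ball in $\OO$. This ball meets $\ZZ_p$ and lies in a wandering Fatou component.
\item There is $T\in\QQ_p[x]$ with $T(\OO)\subseteq\OO$ that has infinitely many maximal isometric cycles in $\OO$.
\end{enumerate}
\end{theorem}

We use five wild critical points with a common critical value. Wildness makes the image of a sphere about a critical point one level deeper than it would be in the tame case. This lets us aim the image one level closer to a critical point than the critical orbit goes. The wandering ball will move to ever deeper spheres in this way. The critical orbit stays behind, in spheres whose dynamics we have already prescribed, and there it gains the expansion needed for the next choice.

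\subsection{The model}
Put $\delta=1$ if $p$ is odd and $\delta=2$ if $p=2$. Choose $L\ge60$ such that $d=5L$ is divisible by $p(p-1)$ but not by $p^2$. Put $c_j=j+1$ for $0\le j\le4$. For $n=5k+j\ge15$, with $0\le j\le 4$, define
\[ B_n=c_j+p^k\ZZ_p,\qquad S_n=B_n\setminus B_{n+5}. \]
The spheres $S_n$ are disjoint from each other and from $p^3\ZZ_p$. The \emph{tiles} of $S_n$ are the balls of depth $k+\delta$ that it contains.

For $n\ge30$ we define a target $\Theta_n$. If $4\nmid n$, put $\Theta_n=B_{\varphi(n)}$, where
\[ \varphi(n)=\begin{cases}n&n\equiv1\pmod4,\\ n-5&n\equiv2\pmod4,\\ n-14&n\equiv3\pmod4.\end{cases} \]
Note that $\varphi(n)\equiv1\pmod4$. If $4\mid n$, let $\Theta_n$ be a tile of $S_{\theta(n)}$. Here we take $\theta(n)=n+4$ to prove part (i) of the theorem, and $\theta(n)=n$ to prove part (ii).

For $n\ge100$, put $a(n)=\varphi(n)-5(\delta+1)$ if $4\nmid n$, and $a(n)=\theta(n)-5$ if $4\mid n$. In all cases $\Theta_n\subseteq B_{a(n)+5}$, and the depth of $\Theta_n$ exceeds that of $B_{a(n)}$ by $\delta+1$. If $4\mid n$ or $\delta=1$, then $a(n)\equiv3\pmod4$, and otherwise $a(n)\equiv2\pmod4$. Going through these cases gives
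\begin{equation}\label{eq:bounds}
4\nmid a(n),\qquad n-29\le a(n)\le n-1,\qquad n-38\le\varphi(a(n))\le n-15.
\end{equation}

Let $g$ be given by Lemma~\ref{lem:runge} for the following models:
\begin{enumerate}
\item on $B_{100+j}$, for $0\le j\le4$, the polynomial $p^{Lj}(x-c_j)^d$;
\item on each tile of $S_n$, for $30\le n<100$ with $4\nmid n$, an affine map onto $\Theta_n$;
\item on $W_{100}=p^{100L}\ZZ_p$, an affine map onto $B_{a(100)}$.
\end{enumerate}
Then $f_t=g+t$ maps $\OO$ into $\OO$ for every $t\in W_{100}$.

\begin{lemma}\label{lem:tile}
For $n\ge100$, every tile $Q$ of $S_n$ is good, and $g(Q)=p^{Ln}(1+p^{\delta+1}\ZZ_p)$.
\end{lemma}
\begin{proof}
Write $n=5k+j$ and $x=c_j+p^ku$. By \eqref{eq:eta}, $g(x)=p^{Ln}(u^d+u^d\eta)$. As a function of $u$ in the closed unit disc, $u^d\eta$ is bounded by $p^{-3}$ and hence is $p^{-3}$-Lipschitz.

The disc of $Q$ is given by $|u-u_0|\le p^{-\delta}$ for some $u_0\in\ZZ_p^\times$. Since $p^{-\delta}<p^{-1/(p-1)}$, the logarithm and exponential give $|u^d-v^d|=|d||u-v|=|u-v|/p$ on this disc. Also $u_0^d\equiv1\pmod{p^{\delta+1}}$, because the exponent of $(\ZZ/p^{\delta+1}\ZZ)^\times$ divides $d$. The term $u^d\eta$ changes neither the ratio nor the image.
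\end{proof}

\subsection{Selection of the parameter}
Say that $S_b$ is \emph{settled} on a ball $W\subseteq W_{100}$ if there is $\ell\ge1$ such that the following holds for every $t\in W$ and every tile $Q$ of $S_b$. We have $f_t^\ell(Q)=\Theta_b$, the balls $f_t^i(Q)$ are good for $0\le i<\ell$, and they have depth at most $Lb+3$ for $1\le i\le\ell$. This property passes to smaller balls $W$. The spheres with affine models are settled on $W_{100}$, with $\ell=1$, since their targets have depth less than $20$.

\begin{prop}\label{prop:select}
There are nested balls $W_n$, $n\ge100$, such that $W_n$ is the base of a window of depth $Ln$ with head $B_{a(n)}$, and $S_n$ is settled on $W_{n+1}$.
\end{prop}
\begin{proof}
The balls $W_{100},B_{a(100)}$ form a window. Suppose that $W_n$ has been constructed. Then every $S_b$ with $30\le b<n$ and $4\nmid b$ is settled on $W_n$. We call these spheres \emph{available}.

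We use two operations on windows with base in $W_n$. The first is to \emph{restrict} the head by Lemma~\ref{lem:window}(i). We call the resulting increase in depth the \emph{cost}. The second applies when the head is a tile of an available sphere $S_b$, or a child of such a tile. Its images, up to the time they reach $\Theta_b$, have depth at most $Lb+4<Ln$. So by Lemma~\ref{lem:window}(ii) we may \emph{pass} through $S_b$ at no cost. The new head is $B_{\varphi(b)}$ or a child of $B_{\varphi(b)}$, respectively. Our task is to settle $S_n$ and reach the head $B_{a(n+1)}$ at a total cost of exactly $L$.

\medskip\noindent\textit{Step 1: settling $S_n$.}
Apply Lemma~\ref{lem:window}(iii) with $\Theta=\Theta_n$ and $e=\delta+1$. By Lemma~\ref{lem:tile}, this settles $S_n$ on the new base, at cost $\delta+1\le3$. Since $\Theta_n\subseteq B_{a(n)+5}$, the new head lies in $S_{a(n)}$. By its depth, it is a child of a tile. The sphere $S_{a(n)}$ is available by \eqref{eq:bounds}, and we pass through it. The head is now a child of $B_h$, where $h=\varphi(a(n))\equiv1\pmod4$.

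This child either equals $B_{h+5}$ or lies in $S_h$. At cost at most $\delta\le 2$, we restrict it to a tile of $S_{h+5}$ or of $S_h$, and pass. As $\varphi(h+5)=\varphi(h)=h$, the head becomes exactly $B_h$.

\medskip\noindent\textit{Step 2: the possible moves.}
Suppose that the head is $B_{h'}$, where $h'\equiv1\pmod4$ and $n-70\le h'\le n-15$. The spheres $S_{h'}$, $S_{h'+5}$ and $S_{h'+10}$ lie in $B_{h'}$ and are available. Restricting to a tile of one of them and passing gives the following moves:
\[
\begin{array}{c|ccc}
\text{sphere}&S_{h'}&S_{h'+5}&S_{h'+10}\\ \hline
\text{cost}&\delta&\delta+1&\delta+2\\
\text{new head}&B_{h'}&B_{h'}&B_{h'-4}
\end{array}
\]

\medskip\noindent\textit{Step 3: reaching $B_{a(n+1)}$.}
Choose $u\in\{4,\dots,8\}$ with $h-4u\equiv a(n+1)\pmod5$. By \eqref{eq:bounds},
\[ n-70\le h-4u\le n-31<a(n+1)\le n. \]
So $B_{a(n+1)}\subset B_{h-4u}$. Starting from $B_h$, make the third move $u$ times, at cost at most $32$. Then restrict to $B_{a(n+1)}$, at cost at most $14$.

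Together with Step 1, this route costs at most $3+2+32+14=51$. It falls short of $L$ by an integer at least $2$, and every such integer is a sum of terms $\delta$ and $\delta+1$. We make up the difference by inserting moves of the first two kinds at $B_h$. The final window has depth $L(n+1)$, and we let $W_{n+1}$ be its base.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zero}]
Let $t\in\ZZ_p$ be the point common to all the $W_n$, and put $T=f_t$. For every $n\ge100$, an iterate of $T$ carries each tile of $S_n$ onto $\Theta_n$ through good balls.

If $n\equiv5\pmod{20}$, then $\Theta_n=B_n$ is a ball about $c_0$ that strictly contains the tile. So the tile contains a repelling periodic point. Thus the critical point $c_0$ is a limit of repelling periodic points. In particular, it lies neither on an attracting cycle nor in an isometric cycle.

Now let $4\mid n$, and let $Q$ be a tile of $S_n$. Every forward image of $Q$ is a good ball in $\ZZ_p$. Hence every iterate of $T$ is a similarity on the disc of $Q$, and the orbit of this disc is bounded. Its points in $K$ form a ball $Q_K$ of $K$ that is stable for $T:\OO\to\OO$, with $r=1$.

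If $\theta(n)=n+4$, then the orbit of $Q$ visits $S_{n+4},S_{n+8},\dots$, and so accumulates on $c_0$. By Lemma~\ref{lem:stable}, $Q_K$ is a wandering ball. By Lemma~\ref{lem:fatou}, it lies in a wandering Fatou component.

If $\theta(n)=n$, take $Q=\Theta_n$. Then $Q_K$ belongs to an isometric cycle. These balls accumulate on $c_0$. Since isometric cycles are compact and avoid $c_0$, no finite number of them contains all these balls.
\end{proof}

\section{Polynomial maps with wandering domains over $\FF_q((\pi))$}\label{sec:p}

In positive characteristic the Frobenius map allows a direct construction, in which the relevant critical point is preperiodic. Let $K=\FF_q((\pi))$, and put $d=p^2$ and $N=d+2p+1$. For $t=(t_0,t_1)\in\OO^2$, define
\[ f_t(x)=\frac{x(1-x^{q-1})^{N+2}}{\pi}+x^d(x-1)^d\bigl(t_0+t_1(x-1)^p+(x-1)^{2p+1}\bigr). \]
Then $f_t(\OO)\subseteq\OO$, the point $0$ is a repelling fixed point, and $1$ is a critical point with $f_t(1)=0$.

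\begin{lemma}\label{lem:linear}
There are $t\in\OO^2$ and a power series $\psi\in u+\pi u^2\OO[[u]]$, converging on the closed unit disc, such that
\[ f_t(\psi(\pi u))=\psi(u),\qquad\psi(t_0)=1,\qquad t_1\psi'(t_0)=1. \]
\end{lemma}
\begin{proof}
Let $\mathcal S$ be the set of series in $u+\pi u^2\OO[[u]]$ whose coefficients tend to $0$. It is complete for the supremum norm and closed under composition. Each of its elements is an isometric bijection of $\OO$ and of the closed unit disc.

The polynomial $f_t(\pi u)$ lies in $\mathcal S$ and is $|\pi|$-Lipschitz as a function of $t$. The operator $\psi(u)\mapsto\psi(\pi u)/\pi$ maps $\mathcal S$ to itself and is $|\pi|$-Lipschitz. So $\psi(u)\mapsto f_t(\psi(\pi u))$ has a unique fixed point $\psi_t\in\mathcal S$, and $t\mapsto\psi_t$ is $|\pi|$-Lipschitz. Put $w_0(t)=\psi_t^{-1}(1)$ and $w_1(t)=1/\psi_t'(w_0(t))$. Since $\psi_t$ is an isometry with integral coefficients, $(w_0,w_1)$ is a $|\pi|$-Lipschitz map of $\OO^2$ to itself. Take $t$ to be its fixed point.
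\end{proof}

\begin{theorem}\label{thm:p}
For $t$ as in Lemma~\ref{lem:linear}, the polynomial $T=f_t$ has a wandering ball about $1+\pi$, which lies in a wandering Fatou component.
\end{theorem}
\begin{proof}
We write $O(y)$ for an element of $\CC_K$ of absolute value at most $|y|$. Since $(1+z)^d=1+z^d$, we have
\begin{equation}\label{eq:local}
T(1+z)=z^d(1+z^d)(t_0+t_1z^p)+z^N+R(z),\qquad R\in\pi^{-1}z^{N+2}\OO[z].
\end{equation}
For $k\ge1$, put $\gamma=\pi^k$, and let $\Delta_k$ be the disc of points $1+z$ with $z=\gamma+O(\gamma^2)$. On this disc $z^p=\gamma^p+O(\gamma^{2p})$ and $z^d=\gamma^d(1+O(\gamma^d))$. As $d\ge2p$, it follows that
\[ T(1+z)=\gamma^d\bigl(t_0+t_1\gamma^p+O(\gamma^{2p})\bigr). \]
Because $\psi(y)=y+O(y^2)$, we can write $T(1+z)=\psi(\gamma^du)$ with $u=t_0+t_1\gamma^p+O(\gamma^{2p})$. The next $dk$ iterates are $\psi(\pi^{dk-i}u)$ for $1\le i\le dk$. They lie in the closed unit disc, and the last one is
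\[ \psi(u)=1+\psi'(t_0)t_1\gamma^p+O(\gamma^{2p})=1+\gamma^p+O(\gamma^{2p}). \]
Thus $T^{dk+1}(\Delta_k)\subseteq\Delta_{pk}$. So the orbit of $\Delta_1$ is bounded and accumulates on $1$. By Lemma~\ref{lem:fatou}, $\Delta_1$ lies in a wandering Fatou component.

It remains to find a stable ball. Consider a disc in $\Delta_k$ whose radius $\rho$ satisfies $\rho^{p-1}<|\gamma|^{2p}$, and two of its points at distance $\sigma>0$. Since $p\nmid N$, the term $z^N$ in \eqref{eq:local} changes between them by exactly $|\gamma|^{d+2p}\sigma$. The first term changes by at most $\max(\sigma^d,|\gamma|^d\sigma^p)$, and $R$ changes by at most $|\gamma|^N\sigma$. Both of these are strictly smaller. So $T$ is a similarity of ratio $|\gamma|^{d+2p}$ on this disc.

Each of the next $dk$ steps takes place in $\{|x|\le|\pi|\}$, where $T$ is a similarity of ratio $1/|\pi|$. The resulting disc in $\Delta_{pk}$ has radius $\rho'=|\gamma|^{2p}\rho$, and $(\rho')^{p-1}<|\gamma^p|^{2p}$. So the argument repeats, and every sufficiently small ball about $1+\pi$ is stable. Its orbit accumulates on the repelling fixed point $0$, so it is wandering by Lemma~\ref{lem:stable}.
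\end{proof}

\begin{remark}
The discs constructed in Theorems~\ref{thm:zero}(i) and~\ref{thm:p} have pairwise disjoint images and are not attracted to a cycle. So the conjecture also fails in the form given in \cite{RL}, which does not depend on a notion of Fatou component. We do not know whether such examples exist with coefficients in a global field. We also do not know whether Corollary~\ref{cor:mixing} holds for polynomials with wild critical points.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Aa} J. Aaronson, \emph{An introduction to infinite ergodic theory}, Math. Surveys Monogr. 50, Amer. Math. Soc., 1997.

\bibitem{Be00} R. L. Benedetto, \emph{$p$-adic dynamics and Sullivan's no wandering domains theorem}, Compositio Math. \textbf{122} (2000), 281--298.

\bibitem{Be02} R. L. Benedetto, \emph{Examples of wandering domains in $p$-adic polynomial dynamics}, C. R. Math. Acad. Sci. Paris \textbf{335} (2002), 615--620.

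\bibitem{Be05} R. L. Benedetto, \emph{Wandering domains and nontrivial reduction in non-archimedean dynamics}, Illinois J. Math. \textbf{49} (2005); arXiv:math/0312034.

\bibitem{Be06} R. L. Benedetto, \emph{Wandering domains in non-archimedean polynomial dynamics}, Bull. London Math. Soc. \textbf{38} (2006); arXiv:math/0312029.

\bibitem{Be19} R. L. Benedetto, \emph{Dynamics in one non-archimedean variable}, Grad. Stud. Math. 198, Amer. Math. Soc., 2019.

\bibitem{Trends} R. Benedetto, L. DeMarco, P. Ingram, R. Jones, M. Manes, J. H. Silverman and T. J. Tucker, \emph{Current trends and open problems in arithmetic dynamics}, arXiv:1806.04980.

\bibitem{BF} D. Blackwell and D. Freedman, \emph{The tail $\sigma$-field of a Markov chain and a theorem of Orey}, Ann. Math. Statist. \textbf{35} (1964), 1291--1295.

\bibitem{BL} A. M. Blokh and M. Yu. Lyubich, \emph{Measurable dynamics of $S$-unimodal maps of the interval}, Ann. Sci. \'Ecole Norm. Sup. \textbf{24} (1991), 545--573.

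\bibitem{BKNS} H. Bruin, G. Keller, T. Nowicki and S. van Strien, \emph{Wild Cantor attractors exist}, Ann. of Math. \textbf{143} (1996), 97--130.

\bibitem{Ch} K. L. Chung, \emph{Markov chains with stationary transition probabilities}, 2nd ed., Springer, 1967.

\bibitem{EL} A. E. Eremenko and M. Yu. Lyubich, \emph{Examples of entire functions with pathological dynamics}, J. London Math. Soc. \textbf{36} (1987), 458--468.

\bibitem{FL} A. Fan and L. Liao, \emph{On minimal decomposition of $p$-adic polynomial dynamical systems}, Adv. Math. \textbf{228} (2011), 2116--2144.

\bibitem{FLWZ} A. Fan, L. Liao, Y. Wang and D. Zhou, \emph{$p$-adic repellers in $\QQ_p$ are subshifts of finite type}, C. R. Math. Acad. Sci. Paris \textbf{344} (2007), 219--224.

\bibitem{FLNW} S. Fan, L. Liao, H. Nie and Y. Wang, \emph{Julia sets and geometrically finite maps over finite extensions of the $p$-adic field}, arXiv:2111.01579.

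\bibitem{Ho} F. Hofbauer, \emph{On intrinsic ergodicity of piecewise monotonic transformations with positive entropy}, Israel J. Math. \textbf{34} (1979), 213--237.

\bibitem{Ke} G. Keller, \emph{Lifting measures to Markov extensions}, Monatsh. Math. \textbf{108} (1989), 183--200.

\bibitem{KLPS} J. Kingsbery, A. Levin, A. Preygel and C. E. Silva, \emph{On measure-preserving $\C^1$ transformations of compact-open subsets of non-archimedean local fields}, Trans. Amer. Math. Soc. \textbf{361} (2009), 61--85.

\bibitem{Ma} M. Martens, \emph{Distortion results and invariant Cantor sets of unimodal maps}, Ergodic Theory Dynam. Systems \textbf{14} (1994), 331--349.

\bibitem{RL} J. Rivera-Letelier, \emph{Wild recurrent critical points}, J. London Math. Soc. \textbf{72} (2005); arXiv:math/0406417.

\bibitem{WS} C. F. Woodcock and N. P. Smart, \emph{$p$-adic chaos and random number generation}, Experiment. Math. \textbf{7} (1998), 333--342.

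\end{thebibliography}
\end{document}
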